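\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\dd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\title{Exact controllability to eigensolutions and the fastest decay\\ of a passive scalar in analytic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffusing scalar on the torus, stirred by an incompressible flow, can decay faster than exponentially. The examples in the literature use velocities with arbitrarily high wave numbers, and in two dimensions these velocities are merely bounded. This paper determines the fastest possible decay when the velocity is uniformly real analytic in space. It is $e^{-ct^5}$ in every dimension $d\geq2$.

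The examples come from treating the velocity as a bilinear control and steering the scalar exactly from one eigensolution to the next. The main step is a crossing of decay rates produced by a travelling shear wave. We also prove that six scalar controls, acting on fixed Fourier modes and tending to zero in time, can make any mean-zero datum on $\T^2$ decay superexponentially.
\end{abstract}

\section{Introduction}

Stirring accelerates diffusion, because it creates fine filaments on which diffusion acts quickly. The limits of this mechanism matter in oceanography, in chemical engineering and in the theory of scalar turbulence. The standard model is
\begin{equation}\label{main}
\dd_t\theta-\Delta\theta+u(t,x)\cdot\nabla\theta=0,\qquad \theta(0)=\theta_0,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, where the velocity $u$ is real and divergence free. Any positive diffusivity reduces to this case by rescaling time.

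For bounded velocities, Miles and Doering \cite{MD}, following Poon \cite{Poon}, showed that the $L^2$ norm of $\theta$ decays at most double exponentially. Their simulations suggested that filaments stop thinning at the Batchelor scale, so that the decay would be at most exponential. Exponential lower bounds are indeed known for some random flows \cite{HPRY}, and for shear flows and rapidly oscillating periodic flows \cite{AX}.

The closest earlier work is by Rowan \cite{Rowan}, who proved that faster decay does occur. He obtained the rate $\exp(-ce^{ct})$ with a bounded velocity on $\T^2$ (see also \cite{KX}), the rate $e^{-ct^2}$ with a Lipschitz velocity on $\T^3$, and a non-explicit superexponential rate with a uniformly smooth velocity on $\T^4$. He asked for better rates and lower dimensions when the velocity is regular.

We answer this question for analytic velocities. This class is natural in the Batchelor regime, where the scalar has much finer scales than the flow. For instance, strong solutions of the Navier--Stokes equations with large-scale forcing are analytic in space \cite{FT}. Many common models even confine the velocity to finitely many Fourier modes.

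Equation \eqref{main} is a parabolic equation with a bilinear control. For systems $y'+Ay+u(t)By=0$, Alabau-Boussouira, Cannarsa and Urbani \cite{ACU} showed that an eigensolution $e^{-\lambda_jt}\phi_j$ can be reached \emph{exactly} from nearby states. Their hypotheses are a gap condition and a spreading condition on $\la B\phi_j,\phi_k\ra$, which make a moment problem solvable. Cannarsa, Duca and Urbani \cite{CDU} extended this to networks. They also handled multiple eigenvalues by filtering the state space to an invariant subspace, and used the free dynamics to enlarge the set of controllable data. Our strategy comes from that work. Exactness is essential here, since any residue left on a slower mode eventually dominates the solution.

Those results do not suffice for our purpose. They do not lead from one eigensolution to a \emph{higher} one, and their constants depend on $j$. We need infinitely many such transitions under a single bound on the control. To state the results, set
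\[
|g|_\rho:=\sum_m|\hat g(m)|e^{\rho|m|},
\]
and let $\|\cdot\|$ be the $L^2$ norm for the normalized measure.

\begin{theorem}\label{thmA}
Let $d\geq2$ and $\rho,U>0$.
\begin{itemize}
\item[(i)] There exists $C=C(d,\rho,U)$ with the following property. If $u$ is measurable and divergence free with $\sup_t|u(t)|_\rho\leq U$, and $0\neq\theta_0\in L^2(\T^d)$, then for some $c>0$
\[
\|\theta(t)\|\geq c\,e^{-Ct^5},\qquad\forall\,t\geq0.
\]
\item[(ii)] There exist $c>0$, $k\in\Z^d\setminus\{0\}$ and a divergence-free $u$, piecewise continuous in time, with $\sup_t|u(t)|_\rho\leq U$, such that the solution with $\theta_0=\cos(k\cdot x)$ satisfies
\[
\|\theta(t)\|\leq e^{-ct^5},\qquad\forall\,t\geq0.
\]
Moreover, $\hat\theta(t,l)=0$ for $|l|<ct^2$.
\end{itemize}
\end{theorem}

Superexponential decay in fact needs no small scales in the velocity at all. Let $\PP_n$ be the space of real mean-zero trigonometric polynomials of degree at most $n$, and consider the six-dimensional space
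\[
E:=\{(V(x_2),W(x_1))\ :\ V\in\PP_2,\ W\in\PP_1\}.
\]

\begin{theorem}\label{thmB}
For every nonzero $\theta_0\in L^2(\T^2,\R)$ of mean zero, there exists a bounded, piecewise continuous $u:[0,\infty)\to E$ such that
\[
\lim_{t\to\infty}u(t)=0,\qquad \lim_{t\to\infty}\frac1t\log\|\theta(t)\|=-\infty .
\]
\end{theorem}

The velocity in Theorem \ref{thmB} depends on $\theta_0$. Our proof gives no explicit rate, and we do not know whether the bound of Theorem \ref{thmA}(i) is attained within $E$.

Passing from mode to mode is a classical way to build fast-decaying solutions \cite{Meshkov}. For \eqref{main}, the reduction to a line of Fourier modes, the exact transfer between pure modes, and the use of a tiny seed to descend to a lower mode all appear in \cite{Rowan}. The way we ascend is different. A travelling shear with two harmonics damps $e^{ijy}$ more strongly than $e^{-ij'y}$, for some $j'>j$. While this shear is on, the ascent becomes a descent. The lower bound is proved by complexifying time and removing the advection with an operator-valued gauge.

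The plan of the paper is the following.
\begin{itemize}
\item Section \ref{S2} reduces \eqref{main} to a bilinear heat equation on the circle and studies the spectrum of the travelling shear.
\item Section \ref{S3} contains the controllability results, first for analytic controls and then for finitely many scalar controls.
\item Section \ref{S4} applies them to the two theorems. Two longer proofs are given in the appendices.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{Shear flows and space filtering}

We write $e_k=e^{ik\cdot x}$. The mean of $g$ is $\la g\ra$, and $g^\circ:=g-\la g\ra$. The norm $|\cdot|_\rho$ is submultiplicative and translation invariant.

We allow complex solutions, whose real parts solve \eqref{main} as well. Controls are always real and piecewise continuous in time. A control \emph{steers} $f_0$ to $f_1$ if the solution issued from $f_0$ ends at a nonzero complex multiple of $f_1$.

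Let $k,m\in\Z^2$ with $k\cdot m^\perp\neq0$, and set $\mu=k\cdot m/|m|^2$ and $k_\perp=k-\mu m$. Suppose that
\begin{equation}\label{oneD}
\dd_tf-\dd_y^2f+iV(t,y)f=0,
\end{equation}
where $V$ is real and both $V$ and $e^{-i\mu y}f$ are $2\pi$-periodic. A direct computation shows that
\begin{equation}\label{filter}
\theta=e^{ik_\perp\cdot x-|k_\perp|^2t}f(|m|^2t,m\cdot x),\qquad
u=\frac{|m|^2m^\perp}{k\cdot m^\perp}\,V(|m|^2t,m\cdot x)
\end{equation}
solve \eqref{main} on $\T^2$. The mode $e^{i(\mu+n)y}$ corresponds to $e_{k+nm}$, and
\begin{equation}\label{size}
|u|_\rho=\frac{|m|^3}{|k\cdot m^\perp|}\,|V|_{\rho|m|}.
\end{equation}
For $k=(N,j)$ and $m=(0,1)$ we simply have $u=(V(t,x_2)/N,0)$.

\subsection{Some spectral properties}

Fix $\rho>0$ and let $v(y)=\cos y+\cos2y$. For an integer $j\geq1$ and $s\geq0$, we consider on $L^2(\T,\C)$ the operator
\[
H_s:=-\dd_y^2-j\dd_y+isj^2v .
\]
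If $\dd_tg+H_sg=0$, then $g(t,y-jt)$ solves \eqref{oneD} with $V=sj^2v(y-jt)$.

\begin{lemma}\label{spec}
There exist $\eps_0\in(0,1)$ and $C>0$, depending only on $\rho$, such that the following holds for $0\leq s\leq\eps_0$. The spectrum of $H_s$ consists of algebraically simple eigenvalues $\lambda_n=n^2-ijn+r_n$, $n\in\Z$, with eigenfunctions $\phi_n=e^{iny+Q_n}$. They depend continuously on $s$, and
\begin{equation}\label{specest}
|Q_n|_{\rho+1}\leq Csj,\qquad |r_n|\leq j^2,\qquad |r_n-r_{n'}|\leq\tfrac j2|n-n'| .
\end{equation}
\end{lemma}

\begin{proof}
We look for $Q_n$ of mean zero, and write $Q_n'=jq_n$. With $D_n=j^{-1}(\dd_y+j+2in)$, the eigenvalue equation becomes
\begin{equation}\label{ric}
q_n=D_n^{-1}\big(isv-(q_n^2)^\circ\big),\qquad r_n=-j^2\la q_n^2\ra .
\end{equation}
The symbol of $D_n$ has real part $1$. Hence, for the norm $|\cdot|_{\rho+1}$, we have $\|D_n^{-1}\|\leq1$ and $\|D_n^{-1}-D_{n'}^{-1}\|\leq2|n-n'|/j$. For small $s$, the contraction principle gives a mean-zero solution of \eqref{ric}, continuous in $s$, with
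\[
|q_n|_{\rho+1}\leq Cs,\qquad |q_n-q_{n'}|_{\rho+1}\leq Cs|n-n'|/j .
\]
This proves \eqref{specest}. In particular, $\im\lambda_n$ is strictly decreasing in $n$.

The operator $H_0$ is normal. The boundary of the rectangle $\{|\re\lambda|\leq M^2+M,\ |\im\lambda|\leq(j+1)M\}$ stays at distance at least $M$ from its spectrum. Since $H_s-H_0$ is bounded, for large integers $M$ the rectangle contains exactly $2M+1$ eigenvalues of $H_s$, counted with algebraic multiplicity. It also contains the distinct numbers $\lambda_n$, $|n|\leq M$. The claim follows.
\end{proof}

We write the Riesz projection associated with $\lambda_n$ as $f\mapsto\pi_n(f)\phi_n$. The functionals $\pi_n$ are norm continuous in $s$. Since $-H_s$ generates an analytic semigroup and has compact resolvent,
\begin{equation}\label{conv}
e^{\lambda_{n_0}t}e^{-tH_s}f\to\pi_{n_0}(f)\phi_{n_0}\quad\text{if }\pi_n(f)=0\text{ for all }n\neq n_0\text{ with }\re\lambda_n\leq\re\lambda_{n_0}.
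\end{equation}
The next lemma is the crossing of decay rates.

\begin{lemma}\label{cross}
After decreasing $\eps_0$, for every $\eps\in(0,\eps_0]$ there exists $j_0(\eps)$ with the following property. If $s=\eps$, $j\geq j_0(\eps)$ and
\[
j':=j+\lceil\eps^3j/100\rceil,
\]
then $j'\leq5j/4$ and $\re(\lambda_j-\lambda_{-j'})\geq\eps^3j^2/20$.
\end{lemma}

\begin{proof}
Let $n=\pm j$ and $z=1\pm2i$. On trigonometric polynomials of degree at most $4$ we have $D_n^{-1}=z^{-1}+O(1/j)$. Iterating \eqref{ric} gives
\[
q_n=i\eps z^{-1}v+\eps^2z^{-3}(v^2)^\circ+O(\eps^3+j^{-1}).
\]
Since $\la v^2\ra=1$ and $\la v^3\ra=3/4$,
\[
j^{-2}r_n=\eps^2z^{-2}-\tfrac32i\eps^3z^{-4}+O(\eps^4+j^{-1}).
\]
The real part of $z^{-2}$ is the same for both signs, whereas $z^{-4}=(-7\pm24i)/625$. Therefore
\[
\re(\lambda_j-\lambda_{-j})=j^2\big(\tfrac{72}{625}\eps^3+O(\eps^4+j^{-1})\big)\geq\tfrac1{10}\eps^3j^2
\]
for $\eps$ small and $j\geq j_0(\eps)$. Finally, \eqref{specest} gives $\re(\lambda_{-j'}-\lambda_{-j})\leq3j(j'-j)\leq\eps^3j^2/20$ for large $j$.
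\end{proof}

We also need an analogue of the spreading condition of \cite{ACU,CDU}.

\begin{lemma}\label{spread}
Let $0<s\leq\eps_0$ and $n\neq n_0$. Then $\pi_n(w\phi_{n_0})\neq0$ for some $w\in\PP_2$.
\end{lemma}

\begin{proof}
We have $\pi_n(f)=\la fb\ra$, where $b\neq0$ is periodic and $-b''+jb'+isj^2vb=\lambda_nb$. The product $g=\phi_{n_0}b$ has mean zero. If the claim fails, then $\hat g(l)=0$ for $|l|\leq2$.

The functions $\psi=e^{jy/2}\phi_{n_0}$ and $\chi=e^{-jy/2}b$ satisfy $\psi''=(P+\delta)\psi$ and $\chi''=(P-\delta)\chi$, where $\delta$ and $P-isj^2v$ are constants. Differentiating $g=\psi\chi$, we find
\[
(g'''-4Pg'-2P'g)'=-4\delta^2g .
\]
The $l$-th Fourier coefficient of this identity reads
\[
(l^4+4\delta^2)\hat g(l)+2l\sum_{|p|\leq2}(2l-p)\hat P(p)\hat g(l-p)=0 .
\]
The coefficient of $\hat g(l+2)$ is nonzero for $l\geq1$, and that of $\hat g(l-2)$ is nonzero for $l\leq-1$. By induction $g=0$. This is impossible, because $\phi_{n_0}$ never vanishes.
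\end{proof}

\section{Controllability results}\label{S3}

\subsection{Exact controllability to eigensolutions with analytic controls}

Our first result is a local exact controllability statement with constants independent of the eigensolution. The proof uses Madelung's amplitude and phase variables, in which the control problem can be solved directly.

\begin{prop}\label{exact}
There exist absolute constants $\delta_0\in(0,1)$ and $C_0$ with the following property. Let $\sigma\geq0$, $\delta\leq\delta_0$ and $\mu\in\R$ with $|\mu|\geq1/2$. Let $w_0,w_1:\T\to\C$ satisfy $|w_a|_{\sigma+1}\leq\delta|\mu|$ for $a=0,1$. Then a control with $|V(t)|_\sigma\leq C_0\delta\mu^2$ steers $e^{i\mu y+w_0}$ to $e^{i\mu y+w_1}$ in \eqref{oneD}, in time $1/|\mu|$.
\end{prop}

\begin{proof}
By reflection we may take $\mu>0$. We may also take $\la w_a\ra=0$. Let $\tau=\mu t\in[0,1]$ and set
\[
f=\exp\big(\mu(iy+\alpha(\tau)+p(\tau,y)+iS(\tau,y))\big),
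\]
with $\alpha,p,S$ real and $p,S$ periodic of mean zero. With $g=S_y$, equation \eqref{oneD} is equivalent to
\begin{gather}
2g+(g^2)^\circ=R:=\mu^{-1}p_{yy}+(p_y^2)^\circ-p_\tau,\label{mad1}\\
\alpha'=\la p_y^2-g^2\ra-1,\qquad V=\mu^2\big(\mu^{-1}g_y+2p_y(1+g)-S_\tau\big).\label{mad2}
\end{gather}
Write $w_a=\mu(p_a+iS_a)$ with $p_a,S_a$ real. Let $p$ be the polynomial of degree three in $\tau$ such that
\[
p(a)=p_a,\qquad p_\tau(a)=\mu^{-1}p_a''+(p_a'^2)^\circ-2S_a'-(S_a'^2)^\circ,\qquad a=0,1.
\]
The derivatives of $p_a,S_a$ up to order five are $O(\delta)$ in $|\cdot|_\sigma$. Hence so are $p_y$, $R$, $R_y$ and $R_\tau$, with absolute constants.

For small $\delta_0$, the map $g\mapsto\frac12(R-(g^2)^\circ)$ is a contraction of the ball $|g|_\sigma\leq1/2$. Its fixed point solves \eqref{mad1}, is real, has mean zero and depends smoothly on $R$. Equation \eqref{mad1} and its derivatives give
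\[
|g|_\sigma\leq|R|_\sigma,\qquad |g_y|_\sigma\leq|R_y|_\sigma,\qquad |g_\tau|_\sigma\leq|R_\tau|_\sigma .
\]
By uniqueness of the fixed point, $g(a)=S_a'$. It remains to let $S$ be the mean-zero primitive of $g$, and to define $\alpha$ and $V$ by \eqref{mad2} with $\alpha(0)=0$.
\end{proof}

We can now connect different eigensolutions.

\begin{prop}\label{moves}
\begin{itemize}
\item[(a)] There exists $C=C(\rho)$ such that, for small $\eps>0$ and all $j$ large in terms of $\eps$, a control with $|V(t)|_\rho\leq C\eps j^2$ steers $e^{ijy}$ to $e^{-ij'y}$ in time at most $C/(\eps^3j)$.
\item[(b)] Let $\mu\in[-2,-3/2]$, $\sigma\geq0$ and $0<\delta\leq\delta_0/4$. A control with $|V(t)|_\sigma\leq16C_0\delta$ steers $e^{i\mu y}$ to $e^{i(\mu+1)y}$ in time at most $4+\sigma+\log(1/\delta)$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Take $s=\eps$ and $M=3\rho+5$. For small $\eps$, \eqref{specest} gives $|(\phi_{-j'}/\phi_j)^{\pm1}|_{\rho+1}\leq e^{(M-1)j}$. The function
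\[
F(t,y)=e^{-\lambda_jt}\phi_j(y-jt)+e^{-Mj}e^{-\lambda_{-j'}t}\phi_{-j'}(y-jt)
\]
solves \eqref{oneD} with $V=\eps j^2v(y-jt)$. At $t=0$, the ratio of the second term to the first has $|\cdot|_{\rho+1}$ norm at most $e^{-j}$. At $T=40M/(\eps^3j)$, the same holds for the inverse ratio, by Lemma \ref{cross}. Taking logarithms, we see that $F(0)=e^{ijy+w}$ and that $F(T)$ is a multiple of $e^{-ij'y+\tilde w}$, where
\[
|w|_{\rho+1},\ |\tilde w|_{\rho+1}\leq C\eps j+2e^{-j}\leq 2C\eps j .
\]
Proposition \ref{exact} steers $e^{ijy}$ to $F(0)$, and $F(T)$ to $e^{-ij'y}$, each in time at most $1/j$.

(b) Let $\nu=\mu+1$, so that $|\nu|\geq1/2$ and $\mu^2-\nu^2\geq2$. Set $\kappa=\delta e^{-\sigma-1}$ and $T=\log(1/\kappa)$. We argue as in (a) with the free solution $F=e^{i\mu y-\mu^2t}+\kappa e^{i\nu y-\nu^2t}$. Both ratios now have $|\cdot|_{\sigma+1}$ norm at most $\delta$, so $|w|_{\sigma+1},|\tilde w|_{\sigma+1}\leq2\delta$. Proposition \ref{exact} applies with $4\delta$ in place of $\delta$.
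\end{proof}

\subsection{Local controllability with finitely many scalar controls}

We consider three systems on complex state spaces $X$:
\begin{itemize}
\item[(S1)] equation \eqref{oneD} on $L^2(\T)$, with $V(t)\in\PP_2$;
\item[(S2)] equation \eqref{main} on the mean-zero subspace of $L^2(\T^2)$, with $u(t)\in E$;
\item[(S3)] the equation $\dd_tg+H_sg+iWg=0$ on $L^2(\T)$, with $W(t)\in\PP_2$.
\end{itemize}
Controls are measured in the supremum norm. The following notion is adapted from Agrachev and Sarychev \cite{AS}.

Let $\phi\in X$, and let $\Pi:X\to\C^n$ be bounded and linear with $\Pi\phi=0$. A system is \emph{solidly controllable at} $(\phi,\Pi)$ if, for all $\beta,\eta>0$, there exist $r,T>0$ with this property. Whenever $f_0\in X$, $b\in\C^n$ and a linear map $\Pi':X\to\C^n$ satisfy
\[
\|f_0-\phi\|+\|\Pi'-\Pi\|+|b|\leq r,
\]
a control bounded by $\eta$, of duration at most $T$, steers $f_0$ to some $f_1$ with $\|f_1-\phi\|\leq\beta$ and $\Pi'f_1=b$.

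To verify this, it suffices to find $\kappa>0$ and controls bounded by $\eta$, of bounded duration, indexed by $\tau$ in the closed unit ball of $\C^n$, as follows. Up to nonzero scalar factors, their propagators should form a bounded, strongly continuous family $M_\tau$ with
\begin{equation}\label{brouwer}
\|M_\tau\phi-\phi\|\leq\beta/2,\qquad|\Pi M_\tau\phi-\kappa\tau|\leq\kappa/2 .
\end{equation}
Indeed, for small $r$ the map $\tau\mapsto\tau-\kappa^{-1}(\Pi'M_\tau f_0-b)$ sends the ball into itself. Brouwer's theorem gives a fixed point $\tau$, and we take $f_1=M_\tau f_0$.

\begin{prop}\label{solid0}
Systems (S1) and (S2) are solidly controllable at $(e_k,\Pi)$, for every Fourier mode $e_k\in X$ and every surjective $\Pi$ with $\Pi e_k=0$.
\end{prop}

\begin{proof}
The proof is given in Appendix \ref{appA}.
\end{proof}

At a Fourier mode the linearized system only reaches neighbouring modes, so that proof is nonlinear. For $s>0$, the moment method applies.

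\begin{prop}\label{solid1}
Let $0<s\leq\eps_0$. Let $I\subset\Z$ be finite and lie strictly on one side of $n_0$. Then (S3) is solidly controllable at $(\phi_{n_0},(\pi_n)_{n\in I})$.
\end{prop}

\begin{proof}
By Lemma \ref{spread}, any $w\in\PP_2$ outside finitely many proper subspaces satisfies $\pi_n(w\phi_{n_0})\neq0$ for all $n\in I$. Fix such a $w$, and set $E_n(t)=e^{-(\lambda_n-\lambda_{n_0})(1-t)}$.

By \eqref{specest}, the numbers $\im(\lambda_n-\lambda_{n_0})$, $n\in I$, are distinct and have the same strict sign. The functions $E_n,\overline{E_n}$ are therefore linearly independent. Choose continuous $\sigma_n$ with $\int_0^1\sigma_nE_{n'}=\delta_{nn'}$ and $\int_0^1\sigma_n\overline{E_{n'}}=0$. For $\tau\in\C^I$, the real function
\[
u_\tau=2\re\sum_{n\in I}d_n\sigma_n,\qquad d_n=\frac{i\tau_n}{\pi_n(w\phi_{n_0})},
\]
solves the moment problem $\int_0^1u_\tau E_n=d_n$, $n\in I$.

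Let $M_\tau$ be $e^{\lambda_{n_0}}$ times the propagator on $[0,1]$ for $W=\kappa u_\tau(t)w$. Duhamel's formula gives $M_\tau\phi_{n_0}=\phi_{n_0}+O(\kappa)$ and $\pi_n(M_\tau\phi_{n_0})=\kappa\tau_n+O(\kappa^2)$. Thus \eqref{brouwer} holds for small $\kappa$.
\end{proof}

\subsection{Global controllability results}

We now follow an eigenfunction while the travelling wave is switched on, change branch, and switch the wave off. This is a quasi-static deformation in the spirit of \cite{CT}.

\begin{prop}\label{upfinite}
Let $\eps,j,j'$ be as in Lemma \ref{cross}. In (S1), a control bounded by $3\eps j^2$ steers $e^{ijy}$ to a state $f$ such that $\hat f(-j')\neq0$ and $\hat f(n)=0$ for $-j'<n\leq j'$.
\end{prop}

\begin{proof}
Let $\RR$ be the set of states to which $e^{ijy}$ can be steered under this bound. It is invariant under translations, since so are the class of controls and the line $\C e^{ijy}$. It is therefore also invariant under (S3), for $0\leq s\leq\eps$ and $W$ bounded by $\eps j^2$. Below, a superscript shows the dependence on $s$.

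Let either $n_0=j$ and $I=\{-3j\leq n<j\}$, or $n_0=-j'$ and $I=\{-j'<n\leq3j\}$. Set $\Pi^s=(\pi_n^s)_{n\in I}$. By \eqref{specest},
\begin{equation}\label{order}
\re\lambda_n^s>\re\lambda_{n_0}^s,\qquad\forall\,n\notin I\cup\{n_0\},\quad 0\leq s\leq\eps .
\end{equation}
We claim that $\phi_{n_0}^s\in\overline\RR$ holds either for all $s\in[0,\eps]$ or for none.

Fix $s$. Solid controllability holds at $(\phi_{n_0}^s,\Pi^s)$, for (S3) if $s>0$ and for (S1) if $s=0$. Apply it with $\eta=\eps j^2$ and $\beta=1/(2\|\pi^s_{n_0}\|)$. Let $s',s''$ be close enough to $s$, and suppose that $\phi_{n_0}^{s'}\in\overline\RR$. We obtain $f\in\RR$ with $\Pi^{s''}f=0$ and $\pi_{n_0}^{s''}(f)\neq0$. By \eqref{conv} and \eqref{order}, $\phi_{n_0}^{s''}\in\overline\RR$. The claim follows by connectedness.

Since $\phi_j^0=e^{ijy}$, we deduce that $\phi_j^\eps\in\overline\RR$. Proposition \ref{solid1} then gives $f\in\RR$ with
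\[
\pi^\eps_{-j'}(f)\neq0,\qquad \pi_n^\eps(f)=0\quad\text{for all other }n\in[-3j,j).
\]
By Lemma \ref{cross}, \eqref{order} and \eqref{conv}, we get $\phi_{-j'}^\eps\in\overline\RR$. The claim for $n_0=-j'$ yields $e^{-ij'y}\in\overline\RR$. One more application of Proposition \ref{solid0} concludes the proof.
\end{proof}

The last result of this section deals with arbitrary data.

\begin{prop}\label{global}
Let $\theta_0\in L^2(\T^2,\R)$ be nonzero with mean zero, let $k\in\Z^2\setminus\{0\}$ and let $r>0$. There exist $T,\gamma>0$ and a piecewise constant $u:[0,T]\to E$ such that $\|\gamma\theta(T)-\cos(k\cdot x)\|<r$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the strong closure of the propagators of such controls. It is a semigroup of contractions. For $w\in E$, the propagator of $w/t$ over time $t$ tends strongly to $e^{-w\cdot\nabla}$ as $t\to0$.

Consider the smooth divergence-free fields $w$ such that $e^{tw\cdot\nabla}\in\mathcal S$ for all real $t$. By the product formulas for flows, they form a Lie algebra, and this algebra is closed under $C^1$ limits. It contains $E$. By Step 1 of Appendix \ref{appA} and density, it contains $\nabla^\perp\psi$ for every $\psi\in C^\infty(\T^2,\R)$.

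Next we use a classical rearrangement argument (see \cite{BG}). On a rectangle $(-a,a)\times(-b,b)$, let $\mathcal A(x)$ be the area enclosed by the level curve of $(a^2-x_1^2)(b^2-x_2^2)$ through $x$. The orbits of $\nabla^\perp\mathcal A$ have period one, so by symmetry its time-$\frac12$ map is $x\mapsto-x$. Replace $\mathcal A$ by a smooth function of $\mathcal A$ that is constant near the centre and near the boundary. This shows that the half-turn of the rectangle belongs to $\mathcal S$.

Thus $\mathcal S$ can exchange the values of a step function on two adjacent cells of a square grid, and so it can permute them arbitrarily. Step functions are dense, and monotone rearrangement is an $L^2$ contraction. Hence the closure of $\mathcal S\theta_0$ contains every function equimeasurable with $\theta_0$.

One such function is $\theta^*=G(k\cdot x)$, with $G$ even and nonincreasing on $(0,\pi)$. Here $\hat G(0)=0$ and $\hat G(1)>0$. Therefore $e^{|k|^2t}e^{t\Delta}\theta^*\to2\hat G(1)\cos(k\cdot x)$. We first fix a large $t$, and then approximate $\theta^*$ closely enough.
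\end{proof}

\section{Applications to the decay of passive scalars}\label{S4}

\subsection{Proof of Theorem \ref{thmA}(ii)}\label{itinerary}

It suffices to treat $d=2$, since we may use functions of $(x_1,x_2)$ only. We describe a cycle of moves, for small $\eps$ and for $N$ large in terms of $\eps$. Cycle $N$ starts from a mode $e_{(N,j)}$ with $\sqrt N\leq|j|\leq4\sqrt N$. The moves are written for $j>0$. For $j<0$ we use the reflection $x_2\mapsto-x_2$.

\emph{Ascent.} As long as $|j|<4\sqrt N$, we pass from $(N,j)$ to $(N,-j')$. After $O(\eps^{-3})$ moves we have $4\sqrt N\leq|j|\leq5\sqrt N$. By Proposition \ref{moves}(a) and \eqref{filter} with $m=(0,1)$, each move takes time at most $C\eps^{-3}N^{-1/2}$, and $|u|_\rho\leq16C\eps$.

\emph{Descent.} Let $k=(N,j)$, $h=\lfloor j/2\rfloor$ and $m=(1,-h)$. We pass from $k$ to $k+m=(N+1,j-h)$. For large $N$,
\[
\mu=\frac{N-jh}{1+h^2}=-2+\frac{4N}{j^2}+O(N^{-1/2})\in\Big[-2,-\frac32\Big],\qquad \sqrt N\leq|m|\leq3\sqrt N,\qquad\frac{|m|^3}{|k\cdot m^\perp|}\leq18 .
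\]
In particular $|k+m|<|k|$. We apply Proposition \ref{moves}(b) with $\sigma=\rho|m|$ and $\delta=\eps$. By \eqref{filter} and \eqref{size}, the move takes time at most $C(\eps,\rho)N^{-1/2}$, and $|u|_\rho\leq288C_0\eps$. Since $2\sqrt N\leq j-h\leq3\sqrt N$, cycle $N+1$ can start.

Fix $\eps$ so small that $|u|_\rho\leq U$ throughout, and run the cycles $N_0,N_0+1,\dots$ with $N_0$ large. By adding free evolution, we may assume that cycle $N$ lasts exactly $KN^{-1/2}$ for a fixed $K$. The cycles then cover $[0,\infty)$, and a time $t$ in cycle $N$ satisfies $t\leq2K\sqrt N$.

During cycle $N$, all frequencies $l$ of $\theta$ satisfy $|l|^2\geq|k_\perp|^2\geq N^2-36N\geq N^2/2$. This gives the claim on the Fourier support. It also gives
\[
\frac d{dt}\log\|\theta\|=-\frac{\|\nabla\theta\|^2}{\|\theta\|^2}\leq-\frac12\Big(\frac t{2K}\Big)^4 .
\]
We integrate and take the real part of $\theta$. \qed

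\subsection{Proof of Theorem \ref{thmA}(i)}

Let $A=-\Delta$, $L(t)=\log\|\theta(t)\|$ and $\Lambda=\|\nabla\theta\|^2/\|\theta\|^2$. Then $L'=-\Lambda$. For $t>0$ we have the classical inequality \cite{Poon,MD}
\begin{equation}\label{poon}
\Lambda'=-\frac{2\|(A-\Lambda)\theta\|^2+2\re\la u\cdot\nabla\theta,(A-\Lambda)\theta\ra}{\|\theta\|^2}\leq\frac{U^2}2\Lambda ,
\end{equation}
which also shows that $\theta(t)$ is never zero. We improve it by means of an approximate convexity property of $L$.

\begin{prop}\label{mean}
There exist $\gamma\in(0,1)$, $C$ and $N_0$, depending only on $d,\rho,U$, such that the following holds. Let $N\geq N_0$, $h=\gamma/\sqrt N$ and $t_0>2h$. If $\Lambda\leq N^2$ on $[t_0-2h,t_0+h]$, then
\[
L(t_0)\leq\frac1{2\pi}\int_0^{2\pi}L(t_0+h\cos\varphi)\,d\varphi+C\sqrt N .
\]
\end{prop}

\begin{proof}
The proof is given in Appendix \ref{appB}.
\end{proof}

Fix $t\geq1$ and let $N^2=\max\{N_0^2,e^{U^2/2}\Lambda(t)\}$. On $[t,t+1]$, inequality \eqref{poon} gives $\Lambda\leq N^2$ and $\Lambda'\leq U^2N^2/2$. The function
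\[
\kappa(\tau)=\frac1{\pi h^2}\int_0^{2\pi}(h|\cos\varphi|-|\tau|)_+\,d\varphi
\]
is a probability density on $[-h,h]$, and
\[
\frac1{2\pi}\int_0^{2\pi}L(t_0+h\cos\varphi)\,d\varphi-L(t_0)=\frac{h^2}4(\kappa*L)''(t_0).
\]
Proposition \ref{mean} thus yields $(\kappa*\Lambda)'\leq CN^{3/2}$ on $[t+2h,t+1-h]$. The upper bound on $\Lambda'$ gives
\[
(\kappa*\Lambda)(t+2h)\leq\Lambda(t)+ChN^2,\qquad\Lambda(t+1)\leq(\kappa*\Lambda)(t+1-h)+ChN^2 .
\]
Since $hN^2\leq N^{3/2}$, we conclude that $\Lambda(t+1)\leq\Lambda(t)+C(1+\Lambda(t))^{3/4}$. Hence $(1+\Lambda)^{1/4}$ grows by at most $C$ per unit of time. Together with \eqref{poon}, this gives $\Lambda(t)\leq C(t^4+\Lambda(1))$ for $t\geq1$. Integrating $L'=-\Lambda$ proves the statement. \qed

\subsection{Proof of Theorem \ref{thmB}}

We work with (S2). For $k\neq0$, let
\[
X_k:=\{\theta\in X\ :\ \hat\theta(k)\neq0,\ \ \hat\theta(l)=0\text{ for all }l\neq k\text{ with }|l|\leq|k|\}.
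\]
If $\theta\in X_k$, then $\|e^{t\Delta}\theta\|\leq e^{-|k|^2t}\|\theta\|$ and $e^{|k|^2t}e^{t\Delta}\theta\to\hat\theta(k)e_k$. We write $k\to_\eta k'$ if there exist $r,T>0$ such that every state within distance $r$ of $e_k$ can be steered into $X_{k'}$, in time at most $T$, by a control bounded by $\eta$.

If $0<|k'|<|k|$, then $k\to_\eta k'$ for every $\eta>0$. This is Proposition \ref{solid0} with $\Pi\theta=(\hat\theta(l))_{0<|l|\leq|k'|}$.

Next, let $k=(N,j)$ and $k'=(N,-j')$, with $j_0(\eps)\leq j\leq4\sqrt N$. By Proposition \ref{upfinite} and \eqref{filter}, some $E$-valued control bounded by $48\eps$ has a propagator $M$ with $Me_k\in X_{k'}$. The functionals
\[
\theta\mapsto\widehat{M\theta}(l),\qquad0<|l|\leq|k'|,\quad l\neq k',
\]
vanish at $e_k$. Let $\Pi$ consist of a basis of their span. Choose $\beta$ so that $\widehat{M\theta}(k')\neq0$ whenever $\|\theta-e_k\|\leq\beta$. Applying Proposition \ref{solid0} with $b=0$, and then $M$, shows that $k\to_{48\eps}k'$.

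We now follow the cycles of Section \ref{itinerary}, noting that $E$ is invariant under the reflection used there. In cycle $N$ we take $\eps=\eps_N$, where $\eps_N\to0$ so slowly that $j_0(\eps_N)\leq\sqrt N$. This gives a chain $k_i\to_{\eta_i}k_{i+1}$, $i\geq0$, with $|k_i|\to\infty$ and $\eta_i\to0$. Let $r_i,T_i$ be the corresponding constants.

Apply Proposition \ref{global} with $k_0$ and $r_0$. The complex state $\gamma\theta(T)+i\sin(k_0\cdot x)$ lies within $r_0$ of $e_{k_0}$. It suffices to make the solution $\Theta$ issued from it decay, and we begin by steering it into $X_{k_1}$.

Suppose that $\Theta(t_i)\in X_{k_i}$. We let it evolve freely for a time at least $T_i+1$, until a multiple of it lies within $r_i$ of $e_{k_i}$. Then we steer it into $X_{k_{i+1}}$, which defines $t_{i+1}$. For $t\in[t_i,t_{i+1}]$, free evolution occupies at least half of $[t_i,t]$, and the norm never increases. Hence
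\[
\|\Theta(t)\|\leq e^{-|k_i|^2(t-t_i)/2}\|\Theta(t_i)\| .
\]
Since $t_i\to\infty$, $|k_i|\to\infty$ and $\eta_i\to0$, the theorem follows. \qed

\appendix

\section{Appendix: Proof of Proposition \ref{solid0}}\label{appA}

Write both systems as $f'+G_uf=0$, with $G_0=A=-\Delta$. Each $-G_u$ generates a contraction semigroup and shifts frequencies by at most $2$. Let $\mathfrak g$ be the real Lie algebra of operators on trigonometric polynomials generated by the $G_u$ with $u$ bounded by $\eta$.

\medskip\noindent\textbf{Step 1: $\mathfrak g\,e_k$ contains $\C e_l$ for every mode $e_l\in X$ with $l\neq k$.}

For (S1), multiplication operators satisfy $[\varphi,[\psi,A]]=-2\varphi'\psi'$. Adding the results for the pairs $(i\cos(2y+a),i\cos y)$ and $(i\sin(2y+a),i\sin y)$ shows that $\cos(y+a)\in\mathfrak g$. Thus $\C e^{\pm iy}\subset\mathfrak g$. By induction, $\C e^{iny}\subset\mathfrak g$ for all $n\neq0$.

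For (S2), define $L_me_l=(m\wedge l)e_{l+m}$, where $m\wedge l=m_1l_2-m_2l_1$. Up to sign, $L_m=\nabla^\perp e_m\cdot\nabla$. The complexification $\mathfrak g_\C$ contains $L_m$ for $|m|=1$. Since $[L_m,L_{m'}]=(m\wedge m')L_{m+m'}$, these four operators generate every $L_m$.

Fix $n\neq0,-k$. Let $\mathcal V$ be the complex space of polynomials $p$ such that the operator $Y_p:e_l\mapsto p(l)e_{l+n}$ belongs to $\mathfrak g_\C$. The elements of $\mathfrak g$ are real operators, so $Y_p+\overline{Y_p}\in\mathfrak g$. This operator maps $e_k$ to $p(k)e_{k+n}+\overline{p(-k)}e_{k-n}$. It therefore suffices to find $p\in\mathcal V$ with $p(k)\neq0=p(-k)$.

The space $\mathcal V$ contains $n\wedge l$. Taking commutators with $A$ shows that it is stable under multiplication by $n\cdot l$. For $m'=n-m$, the operator $[L_{m'},[A,L_m]]$ gives the element
\[
p_m(l)=-(m\wedge n)(2m\cdot l+|m|^2)(n\wedge l)-2(m\cdot m')\big(m\wedge(l+n)\big)(m'\wedge l).
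\]
Its part of degree four in $m$ is $-2|m|^2(m\wedge l)(m\wedge(l+n))$. Hence we can choose $m\in\Z^2$ with $p_m(k)\neq0$ and $p_m(k)+p_m(-k)\neq0$. If $n\cdot k\neq0$, take $p(l)=(n\cdot(l+k))p_m(l)$. Otherwise $n\wedge k\neq0$, and we take $p(l)=p_m(l)+p_m(-k)(n\wedge l)/(n\wedge k)$.

\medskip\noindent\textbf{Step 2: a finite-dimensional system.}

Let $\C^n$ now denote the range of $\Pi$. By Step 1, there are iterated commutators $Y_1,\dots,Y_{2n}$ of the $G_u$, of lengths $r_i$, such that the vectors $\Pi Y_ie_k$ form a real basis of $\C^n$. Let $\xi_i$ be the component of $Y_ie_k$ orthogonal to $e_k$, and let $R=2\max_i r_i$.

Let $\mathcal J$ be the finite-dimensional space of polynomials $\zeta=\sum_{r=1}^R\delta^r\zeta_r$ in a variable $\delta$, where $\zeta_r\in X$ has frequencies in $0<|l-k|\leq2r$. Consider the equation $f'+\delta G_uf=0$ modulo $\delta^{R+1}$, and write $f/\hat f(k)=e_k+\zeta$. We obtain on $\mathcal J$ the polynomial system
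\begin{equation}\label{jet}
\zeta'=-\delta F_{G_u}(\zeta),\qquad F_Y(\zeta):=Y(e_k+\zeta)-\la Y(e_k+\zeta),e_k\ra(e_k+\zeta).
\end{equation}
It is triangular, so its flows are complete. The map $Y\mapsto F_Y$ preserves brackets up to sign, because $F_Y$ is the vector field induced by $Y$ on projective space.

We use two classical facts on analytic vector fields \cite[Chapter 5 and Section 8.1]{AgS}.
\begin{itemize}
\item The orbit $\mathcal O$ of $0$ is an immersed submanifold, whose tangent spaces are spanned by the iterated brackets (Nagano). In particular, $\delta^{r_i}\xi_i\in T_0\mathcal O$.
\item For some piecewise constant control, the endpoint from $0$, as a function of the positive durations $\mathbf t$ of the pieces, has rank $\dim\mathcal O$ at some $\mathbf t^0$ (Krener).
\end{itemize}

\noindent\textbf{Step 3: every piecewise constant control can be continued so that \eqref{jet} returns to $0$.}

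We use the symmetrization idea of Sussmann \cite{Sus}. Suppose that a control leads $0$ to $\delta^r\zeta_r+O(\delta^{r+1})$. Its formal propagator is $I+O(\delta)$. So it leads any $\delta^r\zeta_r'+O(\delta^{r+1})$ to $\delta^r(\zeta_r'+\zeta_r)+O(\delta^{r+1})$.

Translating the control by $a$ replaces $\zeta_r$ with $e^{-ik\cdot a}\zeta_r(\cdot+a)$. The sum of these functions vanishes when $a$ runs over the grid of mesh $2\pi/(2R+1)$ in the torus. Concatenating all these translates, beginning with $a=0$, therefore leads $0$ to $O(\delta^{r+1})$. After at most $R$ rounds we reach $0$.

\medskip\noindent\textbf{Step 4: conclusion.}

Append to Krener's control the continuation that Step 3 provides for $\mathbf t^0$, and keep this continuation fixed. Its flow is a diffeomorphism of $\mathcal O$. The resulting smooth endpoint map $\mathcal E$ thus satisfies $\mathcal E(\mathbf t^0)=0$, and $d\mathcal E(\mathbf t^0)$ is onto $T_0\mathcal O$. Choose vectors $\mathbf v_i$ with $d\mathcal E(\mathbf t^0)\mathbf v_i=\delta^{r_i}\xi_i$.

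Now let $\delta$ be a small positive number. For $\tau=\sum_i\tau_i\Pi\xi_i$ in the unit ball, with $\tau_i\in\R$, set
\[
\mathbf t=\mathbf t^0+\sum_i\tau_i\delta^{R-r_i}\mathbf v_i .
\]
Apply the corresponding control to the true system, with all durations multiplied by $\delta$. Let $M_\tau$ be its propagator, normalized by $\la M_\tau e_k,e_k\ra=1$. By Taylor's formula for each semigroup, $M_\tau e_k-e_k$ equals the value of the polynomial $\mathcal E(\mathbf t)$ at $\delta$, up to $O(\delta^{R+1})$ in $L^2$. Since $\delta|\mathbf t-\mathbf t^0|^2=O(\delta^{R+1})$, we get
\[
M_\tau e_k=e_k+\delta^R\sum_i\tau_i\xi_i+O(\delta^{R+1}),
\]
uniformly in $\tau$. Hence \eqref{brouwer} holds with $\kappa=\delta^R$ for small $\delta$. \qed

\section{Appendix: Proof of Proposition \ref{mean}}\label{appB}

The proof is an operator version of the Bers--Vekua similarity principle. The gauge is built by a KAM-type iteration, in norms like those used for quantum normal forms \cite{BGP}. All constants depend only on $d,\rho,U$, and $N$ is large.

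\medskip\noindent\textbf{Step 1: truncation of the advection.}

We first use the analytic smoothing argument of \cite{FT}. Let $D=-i\nabla$ and $|t-t_0|\leq h$. For $0\leq s\leq1/N$, the function $f(s)=e^{\rho Ns|D|}\theta(t-1/N+s)$ satisfies
\[
\tfrac12\tfrac d{ds}\|f\|^2\leq-\|\nabla f\|^2+(\rho N+U)\|\nabla f\|\|f\|\leq\tfrac14(\rho N+U)^2\|f\|^2 .
\]
To justify this, replace $|D|$ by $\min\{|D|,M\}$ and let $M\to\infty$. Since $1/N\leq h$, the hypothesis on $\Lambda$ gives $\|\theta(t-1/N)\|\leq e^N\|\theta(t)\|$. Thus
\begin{equation}\label{gevrey}
\|e^{\rho|D|}\theta(t)\|\leq e^{C_1N}\|\theta(t)\| .
\end{equation}

Fix $K\geq1$ with $\rho K\geq2(C_1+1)$, and $\psi_0\in C_c^\infty(\R^d,\R^d)$ with $\psi_0(\xi)=\xi$ for $|\xi|\leq2K$. Let $\psi$ be the convolution of $N\psi_0(\cdot/N)$ with the centred Gaussian density of covariance $N\,\mathrm{Id}$. Then $|\psi(\xi)-\xi|\leq Ce^{-cN}$ for $|\xi|\leq KN$, and $|\psi(\xi)-\xi|\leq C|\xi|$ elsewhere. By \eqref{gevrey},
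\begin{equation}\label{tail}
\|(\psi(D)-D)\theta(t)\|\leq Ce^{-cN}\|\theta(t)\| .
\end{equation}
Moreover, $\psi(\xi)=\int\check\psi(a)e^{ia\cdot\xi}da$, with $\check\psi(a)=N^{d+1}\check\psi_0(Na)e^{-N|a|^2/2}$. Hence
\begin{equation}\label{check}
\int|\check\psi(a)|e^{\rho\sqrt N|a|}\,da\leq CN .
\end{equation}

On the disc $|z|\leq h$, with $z=\tau+i\sigma$, define
\[
\Theta(z)=e^{-i\sigma A}\theta(t_0+\tau),\qquad B_0(z)=e^{-i\sigma A}\,iu(t_0+\tau)\cdot\psi(D)\,e^{i\sigma A},\qquad\bar\dd=\dd_\tau+i\dd_\sigma .
\]
Then $\log\|\Theta(z)\|=L(t_0+\tau)$. By \eqref{main} and \eqref{tail},
\begin{equation}\label{dbar}
\|\bar\dd\Theta+B_0\Theta\|\leq Ce^{-cN}\|\Theta\| .
\end{equation}

For a bounded measurable $F$ on the disc with values in a Banach space, let $\mathcal TF$ be its convolution with $1/(2\pi z)$. This function is continuous, $\bar\dd\mathcal TF=F$ and $\sup\|\mathcal TF\|\leq h\sup\|F\|$. Below we only differentiate continuous functions whose distributional $\bar\dd$ derivative is bounded. The product rule holds for them by mollification.

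\medskip\noindent\textbf{Step 2: commutator estimates.}

For $(m,a)\in\Z^d\times\R^d$, let $W_{m,a}f(x)=e^{im\cdot x}f(x+a)$ and $\omega(m,a)=|m|+\sqrt N|a|$. We represent operators by symbols, and set
\[
Y=\sum_m\int Y(m,a)W_{m,a}\,da,\qquad[Y]_r:=\sum_m\int|Y(m,a)|e^{r\omega(m,a)}\,da .
\]
The $W_{m,a}$ are unitary, so $\|Y\|\leq[Y]_r$. Commutators are computed on symbols through
\[
[W_{m,a},W_{m',a'}]=(e^{im'\cdot a}-e^{im\cdot a'})W_{m+m',a+a'} .
\]
The scalar factor is bounded by $N^{-1/2}\omega(m,a)\omega(m',a')$. An $n$-fold commutator therefore carries a factor at most $N^{-n/2}\omega_1\cdots\omega_n\Omega^n$, where $\Omega=\omega_0+\dots+\omega_n$. Using $\omega_i\leq(4/r)e^{r\omega_i/4}$ and $\Omega^n\leq n!\,(4/r)^ne^{r\Omega/4}$, we obtain
\begin{equation}\label{adest}
[\ad_\Phi^nY]_{r/2}\leq n!\,\Big(\frac{16[\Phi]_r}{r^2\sqrt N}\Big)^n[Y]_r .
\end{equation}

We have $e^{-i\sigma A}W_{m,a}e^{i\sigma A}=e^{-i\sigma|m|^2}W_{m,a-2\sigma m}$. For $|\sigma|\leq N^{-1/2}$, this conjugation increases $\omega$ by at most $2|m|$. With $r_0=\rho/3$, estimate \eqref{check} gives $\sup_z[B_0]_{r_0}\leq C_2N$, where $C_2$ does not depend on $\gamma$.

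\medskip\noindent\textbf{Step 3: iteration.}

Starting from $\Theta_0=\Theta$, define
\[
\Phi_\nu=\mathcal TB_\nu,\qquad\Theta_{\nu+1}=e^{\Phi_\nu}\Theta_\nu,\qquad B_{\nu+1}=\sum_{n\geq1}\frac n{(n+1)!}\ad^n_{\Phi_\nu}B_\nu .
\]
The formula $\bar\dd e^{\Phi_\nu}=\int_0^1e^{s\Phi_\nu}B_\nu e^{(1-s)\Phi_\nu}ds$ shows that
\begin{equation}\label{gauge}
(\bar\dd+B_{\nu+1})\Theta_{\nu+1}=e^{\Phi_\nu}(\bar\dd+B_\nu)\Theta_\nu .
\end{equation}
Set $r_\nu=2^{-\nu}r_0$, $b_\nu=\sup_z[B_\nu]_{r_\nu}$ and $x_\nu=16hb_\nu/(r_\nu^2\sqrt N)$. If $x_\nu\leq1/8$, then \eqref{adest} gives $b_{\nu+1}\leq2x_\nu b_\nu\leq b_\nu/4$, and so $x_{\nu+1}\leq x_\nu$. Since $x_0\leq16\gamma C_2/r_0^2$, we can fix $\gamma$ so that $x_0\leq1/8$. Then $b_\nu\to0$ and
\[
\sum_\nu\sup_z\|\Phi_\nu\|\leq2hb_0\leq C\sqrt N .
\]
Choose $\nu$ with $b_\nu\leq1/2$, and let $\Psi=\Theta_\nu$. We have $\big|\log\|\Psi\|-\log\|\Theta\|\big|\leq C\sqrt N$. By \eqref{dbar} and \eqref{gauge},
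\[
\|\bar\dd\Psi\|\leq\big(\tfrac12+Ce^{2C\sqrt N-cN}\big)\|\Psi\|\leq\|\Psi\| .
\]

\noindent\textbf{Step 4: subharmonicity.}

The rank-one operator $Z=-\la\,\cdot\,,\Psi\ra\,\bar\dd\Psi/\|\Psi\|^2$ satisfies $\|Z\|\leq1$ and $\bar\dd\Psi=-Z\Psi$. Since $h\leq1/4$, the contraction principle gives a continuous solution of $G=I+\mathcal T(GZ)$ with $\|G-I\|\leq1/3$. Then $\bar\dd(G\Psi)=0$.

Thus $G\Psi$ is holomorphic in the disc and continuous up to its boundary, so $\log\|G\Psi\|$ is subharmonic. This function differs from $L(t_0+\re z)$ by at most $C\sqrt N$. The mean value inequality on $|z|=h$ concludes the proof. \qed

\end{document}
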